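# Local exchanges: the Erdős–Nešetřil induced matching problem and the asymptotic form of Reed's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph with maximum degree at most $\Delta$ and induced matching number $\nu_s$ has at most $(\Delta^2+\lfloor\Delta/2\rfloor^2)\,\nu_s$ edges. This is sharp for all $\Delta$ and $\nu_s$, and it solves the first of the two problems on induced matchings posed by Erdős and Nešetřil in 1985. The proof is an exchange argument. Applying the same exchanges to the colour classes of a random maximum partial colouring, we then prove Reed's conjecture asymptotically: every graph satisfies $\chi\le\frac12(\Delta+\omega)+O((\Delta\log\Delta)^{2/3})$.

## 1. Introduction

Graphs are finite and simple, and logarithms are natural. We write $e(G)$ for the number of edges of $G$ and $N(v)$ for the open neighbourhood of $v$. Two edges *conflict* if they share an end or are joined by an edge. An *induced matching* is a set of edges no two of which conflict, and $\nu_s(G)$ is the largest size of an induced matching.

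### Induced matchings

Erdős and Nešetřil posed two problems about graphs of maximum degree $\Delta$; see [10].

1. How many edges can such a graph have if $\nu_s\le k$?
2. How many induced matchings are needed to partition its edges? This number is the *strong chromatic index* $\chi'_s$.

Put $r=\lfloor\Delta/2\rfloor$ and
$$F(\Delta)=\Delta^2+r^2\le\tfrac54\Delta^2 .$$
Blow up the vertices of $C_5$, in cyclic order, into independent sets of sizes $r,r,r,\Delta-r,\Delta-r$. The resulting graph has maximum degree $\Delta$, has $F(\Delta)$ edges, and has $\nu_s=1$. The conjectured answers to the two problems are accordingly $kF(\Delta)$ and $F(\Delta)$.

The first problem was solved for $k=1$ by Chung, Gyárfás, Tuza and Trotter [6], and for bipartite graphs by Faudree, Gyárfás, Schelp and Tuza [10]. It is also solved for $\Delta\le4$; see [14]. In general, the local search of Gotthilf and Lewenstein [12] gives $e(G)\le(\frac32\Delta^2-\frac12\Delta)\nu_s(G)$. For large $\Delta$, the best bound I know comes from Wang's recent result $\chi_s'\le1.3332\Delta^2$ [19]. Lu, Qiao, Ying and Song [16] recently proved a different relaxation of the second problem: a set of pairwise conflicting edges has size at most $F(\Delta)$.

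We solve the first problem completely.

**Theorem 1.** *Every graph $G$ of maximum degree at most $\Delta$, where $\Delta\ge1$, satisfies*
$$e(G)\le F(\Delta)\,\nu_s(G).$$
*An induced matching of size at least $e(G)/F(\Delta)$ can be found in polynomial time.*

Disjoint copies of the blow-up show that this is sharp for every $\Delta$ and every value of $\nu_s$.

Baste, Fürst and Rautenbach [1] conjectured that the same blow-up maximizes the integrality gap $\nu_s^*/\nu_s$ of a linear programming relaxation of $\nu_s$. A $\Delta$-regular graph has $\nu_s^*=e(G)/(2\Delta-1)$, and the blow-up has $\nu_s^*\ge F(\Delta)/(2\Delta-1)$. So Theorem 1 proves their inequality for all regular graphs. It also gives the approximation ratio $\frac58\Delta+O(1)$ on regular graphs, improving the ratio $\frac34\Delta+O(1)$ of [12].

### Reed's conjecture

Reed [18] conjectured that every graph with maximum degree $\Delta$ and clique number $\omega$ has chromatic number $\chi\le\lceil(\Delta+1+\omega)/2\rceil$. He proved that
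$$\chi\le\lceil(1-\eta)(\Delta+1)+\eta\omega\rceil$$
for some $\eta>0$. For large $\Delta$, Bonamy, Perrett and Postle [4] obtained $\eta=1/26$, and Delcourt and Postle [7] obtained $\eta=1/13$. Hurley, de Joannis de Verclos and Kang [13] obtained $\eta=0.119$, which is the best value I know. The conjecture holds for the fractional chromatic number [17, Chapter 21].

We obtain every $\eta<1/2$, up to an error $o(\Delta)$, in the following stronger form.

**Theorem 2.** *There is an absolute constant $C$ such that every graph $G$ of maximum degree $\Delta\ge2$ has the following properties.*

**(a)** $\displaystyle \chi(G)\le\frac{\Delta+\omega(G)}2+C(\Delta\log\Delta)^{2/3}$.

**(b)** *If $\gamma>\Delta/2$ and*
$$\sum_{v\in K}\frac1{2\gamma-d(v)}\le1\qquad\text{for every clique }K,$$
*then $\chi(G)\le\gamma+C\Delta^{3/4}(\log\Delta)^{1/2}$.*

The main term in (a) is best possible. Replacing each vertex of $C_5$ by a clique of size $t$ gives $\Delta=3t-1$, $\omega=2t$ and $\chi\ge5t/2$.

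Let $\omega(v)$ be the size of a largest clique containing $v$. Part (b) applies with $\gamma=\max_v(d(v)+\omega(v))/2$. It therefore also proves King's local strengthening of Reed's conjecture [15] up to an error $o(\Delta)$.

We do not prove the exact form of Reed's conjecture or the conjecture of [1] for irregular graphs. We also do not improve the bound of [19] on $\chi_s'$.

### Method and credit

Both proofs start from one observation. In a maximum independent set, the vertices that can be exchanged for a given member form a clique, and every outside vertex that cannot be exchanged in has at least two neighbours in the set. This observation underlies the work of Fajtlowicz [9], the algorithm of [12], and the fractional theorem in [17].

For Theorem 1 we add a secondary optimization and a sharp inequality for $2K_2$-free graphs. The proof of that inequality studies the edges outside a neighbourhood, as Faron and Postle [11] do for sets of pairwise conflicting edges.

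For Theorem 2 we show that exchanges spread out the uncoloured vertices of a uniformly random maximum partial colouring. Combining a uniformly random partial colouring with the lopsided local lemma follows Bernshteyn [3]. Lemma 7 is an exchangeable-pairs estimate in the spirit of Chatterjee [5]. The main new step is the recursion in Lemmas 8 and 9.

## 2. Proof of Theorem 1

A graph is *$2K_2$-free* if every two of its edges conflict. A vertex or a set is *complete* to a set $Y$ if all possible edges to $Y$ are present. We write $e(X)$ for the number of edges inside $X$, and $e(X,Y)$ for the number of edges between disjoint sets $X$ and $Y$.

We use the following structure theorem.

**Theorem 3** (Chung, Gyárfás, Tuza and Trotter [6]). *Let $J$ be a nonempty $2K_2$-free graph without isolated vertices. Then one of the following holds.*

1. *$J$ has a clique of size at least $3$ such that every other vertex has a neighbour in the clique.*
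2. *$J$ is obtained from $C_5$ by blowing up each vertex into a nonempty independent set.*
3. *$J$ is bipartite, and each class contains a vertex complete to the other class.*

For edges $f$ and $g$, let $\mu(f,g)$ be the number of adjacent pairs $(x,y)$ with $x\in f$ and $y\in g$. Then $f$ and $g$ conflict if and only if $\mu(f,g)\ge1$. This includes the case $f=g$.

For an edge $f$ of a graph $H$, define
$$\varphi_H(f)=\sum_{g\in E(H)}\bigl(2-\mu(f,g)\bigr).$$
Let $z(v)$ be the number of edges of $H$ with no end in $N(v)$. Since $\mu(uv,g)=|g\cap N(u)|+|g\cap N(v)|$, we have
$$\varphi_H(uv)=z(u)-e(N(u))+z(v)-e(N(v)).\tag{1}$$
Summing over vertices instead of edges gives
$$\varphi_H(uv)=\sum_{w}d(w)\bigl(1-|N(w)\cap\{u,v\}|\bigr)\le\sum_{w\notin N(u)\cup N(v)}d(w).\tag{2}$$

**Lemma 4.** *Let $H$ be a $2K_2$-free graph with at least one edge and maximum degree at most $\Delta$. Then some edge $f$ satisfies $\varphi_H(f)\le2r^2$, where $r=\lfloor\Delta/2\rfloor$.*

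*Proof.* Delete the isolated vertices, and choose an edge $uv$ maximizing $d(u)+d(v)$. We shall show that either the lemma holds for $H$, or
$$z(v)\le r^2+e(N(u)).\tag{3}$$
The same argument applies with $u$ and $v$ exchanged. The two versions of (3), together with (1), then give $\varphi_H(uv)\le2r^2$.

We may assume $z(v)>0$. Let $J$ be $H-N(v)$ with its isolated vertices removed. Then $J$ is $2K_2$-free, $v\notin V(J)$, and $e(J)=z(v)$. Every $x\in V(J)$ has $d_J(x)=d(x)-|N(x)\cap N(v)|$. We use three facts.

- **(F1)** Every $w\in N(v)$ is adjacent to an end of every edge of $J$, because that edge conflicts with $vw$.
- **(F2)** Every edge $ab$ of $J$ satisfies $d_J(a)+d_J(b)\le d(a)+d(b)-d(v)\le d(u)\le\Delta$. This follows from (F1) and the choice of $uv$.
- **(F3)** Every $x\in N(u)$ has $d(x)\le d(v)$, by the choice of $uv$.

We consider the three cases of Theorem 3 for $J$. Write $n=|V(J)|$.

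**Case 1: $J$ has a dominating clique $K$ of size $j\ge3$.**

By (F1), each vertex of $N(v)$, including $u$, has at least $j-1$ neighbours in $K$. Apply (F3) to $j-2$ vertices of $K\cap N(u)$. The two remaining vertices of $K$ are adjacent, so their degrees sum to at most $d(u)+d(v)$. Hence $\sum_{x\in K}d(x)\le d(u)+(j-1)d(v)$, and therefore $\sum_{x\in K}d_J(x)\le d(u)\le\Delta$.

Since $K$ is dominating, $n\le j+\Delta-j(j-1)\le\Delta-3$. By Cauchy–Schwarz and (F2),
$$\frac{4e(J)^2}{n}\le\sum_{x\in V(J)}d_J(x)^2=\sum_{ab\in E(J)}\bigl(d_J(a)+d_J(b)\bigr)\le\Delta\,e(J).$$
Thus $e(J)\le\Delta(\Delta-3)/4\le r^2$, and (3) holds.

**Case 2: $J$ is a blow-up of $C_5$.**

Let $Z$ be a five-cycle with one vertex in each class. By (F1), each vertex of $N(v)$ has at least three neighbours on $Z$. In particular, $e(N(u))\ge1$.

Apply (F3) to one neighbour of $u$ on $Z$, and split the other four vertices of $Z$ into two edges. This gives $\sum_{x\in Z}d(x)\le2d(u)+3d(v)$. Consequently
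$$2n=\sum_{x\in Z}d_J(x)\le2d(u),$$
so $n\le2r+1$. Each vertex of $J-Z$ has two neighbours on $Z$, and $J-Z$ is triangle-free. By Mantel's theorem,
$$e(J)\le5+2(n-5)+\frac{(n-5)^2}4=\frac{(n-1)^2}4+1\le r^2+1 .$$
So (3) holds.

**Case 3: $J$ is bipartite.**

Let the classes be $A$ and $B$, of sizes $\alpha\ge\beta\ge1$. Choose $a\in A$ complete to $B$ and $b\in B$ complete to $A$. By (F2), $\alpha+\beta\le\Delta$. If $\alpha+\beta\le2r$, then $e(J)\le r^2$ and (3) holds. This finishes the proof for even $\Delta$.

It remains to treat $\alpha+\beta=\Delta=2r+1$. Here $\beta\le r$, and we find the required edge directly.

Equality holds throughout (F2) for the edge $ab$. Hence $N(v)$ is the disjoint union of
$$P=N(v)\cap N(a)\qquad\text{and}\qquad Q=N(v)\cap N(b).$$
By (F1), $P$ is complete to $A$ and $Q$ is complete to $B$. The degree bound now shows that:

- $|P|\le\alpha$ and $|Q|\le\beta$;
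- each vertex of $P$ has at most $\beta$ neighbours outside $A$;
- each vertex of $Q$ has at most $\alpha$ neighbours outside $B$.

Let $T=V(H)\setminus(A\cup B\cup P\cup Q)$. Then $v\in T$, and all neighbours of vertices of $T$ lie in $P\cup Q$. By (2), $\varphi_H(ab)\le e(T,P)+e(T,Q)$. Since $2r^2\ge\beta(\Delta-1)$, we may assume
$$e(T,P)+e(T,Q)>\alpha\beta+\beta(\beta-1).\tag{4}$$
As $e(T,Q)\le\alpha\beta$, this implies $P\ne\emptyset$.

The vertex $a$ has no neighbour in $T\cup Q$, and $b$ has none in $T\cup P$. Comparing with the edges $pa$ and $qb$ therefore gives:

- **(F4)** Each $p\in P$ is adjacent to an end of every edge between $T$ and $Q$.
- **(F5)** Each $q\in Q$ is adjacent to an end of every edge between $T$ and $P$.

Fix $p\in P$ with the fewest neighbours in $Q$, and let $j$ be their number. Then $e(T,P)\le\alpha(\beta-j)$. By (F4), a vertex of $Q\setminus N(p)$ has all its $T$-neighbours in $N(p)\cap T$, a set of size at most $\beta-j$. So $e(T,Q)\le j\alpha+(\beta-j)^2$. The sum of these two bounds is $\alpha\beta+(\beta-j)^2$, so (4) forces $j=0$.

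It follows that
$$e(T,P)+e(T,Q)\le\beta|P|+|Q|\,|N(p)\cap T|.$$
By (4), we must have $|P|=\alpha$ and $|Q|=|N(p)\cap T|=\beta$. In particular, no vertex of $P$ is complete to $Q$, because it is already adjacent to all of $A\cup\{v\}$.

We now determine the neighbourhoods.

- Suppose $t\in T\setminus N(p)$. By (F4), $t$ has no neighbour in $Q$, so it has a neighbour $p'\in P$. By (F5), $p'$ is complete to $Q$, a contradiction. Thus $T\subseteq N(p)$ and $|T|=\beta$. By (F5), $T$ is complete to $Q$.
- Each $p'\in P$ has a non-neighbour in $Q$, so it is complete to $T$ by (F4). Thus $N(p')=A\cup T$.
- Each $a'\in A$ is adjacent to all of $P\cup\{b\}$, so it has a non-neighbour $q\in Q$. For $b'\in B$, the edges $a'p$ and $qb'$ conflict, and the only possible joining edge is $a'b'$. Thus $N(a')=P\cup B$.

The vertices outside $N(p)\cup N(a)$ are exactly those of $Q$. They form an independent set because $H$ is $2K_2$-free. Each of them therefore has neighbourhood $B\cup T$. By (2), $\varphi_H(pa)\le2\beta^2\le2r^2$. ∎

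*Proof of Theorem 1.* Let $c(f)$ be the number of edges of $G$ that conflict with $f$, including $f$ itself. Start with $M=\emptyset$. Perform the following operations for as long as possible, always keeping $M$ an induced matching:

1. add an edge;
2. replace one edge by two;
3. replace an edge $f$ by an edge $g$ with $c(g)<c(f)$.

The first two operations increase $|M|$. The third preserves $|M|$ and decreases the nonnegative integer $\sum_{f\in M}c(f)\le e(G)^2$. So the process stops in polynomial time.

For $f\in M$, let $H_f$ be the subgraph induced by the vertices adjacent to no end of an edge of $M\setminus\{f\}$. Its edges are exactly those that conflict with no edge of $M\setminus\{f\}$, and they include $f$. Since operation 2 is unavailable, $H_f$ is $2K_2$-free.

Since operation 1 is unavailable, every edge of $G$ conflicts with some edge of $M$. If it conflicts only with $f$, then it lies in $H_f$. Hence
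$$2e(G)\le\sum_{f\in M}\bigl(c(f)+e(H_f)\bigr).\tag{5}$$

Fix $f\in M$, and let $g\in E(H_f)$ be given by Lemma 4. Since operation 3 is unavailable, $c(f)\le c(g)$. Moreover,
$$\sum_{h\in E(G)}\mu(g,h)=\sum_{x\in g}\ \sum_{y\in N_G(x)}d_G(y)\le2\Delta^2 .$$
Every edge of $H_f$ conflicts with $g$, so
$$c(g)\le2\Delta^2-\sum_{h\in E(H_f)}\bigl(\mu(g,h)-1\bigr).$$
As $H_f$ is induced, $\mu$ takes the same values in $H_f$ as in $G$. Therefore
$$c(f)+e(H_f)\le2\Delta^2+\varphi_{H_f}(g)\le2F(\Delta).$$
Now (5) gives $e(G)\le F(\Delta)|M|$. ∎

## 3. Proof of Theorem 2

Both parts follow from one statement.

**Proposition 5.** *Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge2$. Let $k$ be a positive integer, $s>0$ and $0<\varepsilon<1$. Suppose there are numbers $s_v$ with $s\le s_v\le2k-d_G(v)$ for every vertex $v$, and*
$$\sum_{v\in K}\frac1{s_v}\le1-\varepsilon\qquad\text{for every clique }K.\tag{6}$$
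*Put $\ell=\varepsilon^{-1}\log^2\Delta$. Then, with an absolute implied constant,*
$$\chi(G)\le k+O\!\left(\ell+\frac{\Delta}{\varepsilon s}\Bigl(\ell+\frac\Delta s\Bigr)\right).$$

*Deduction of Theorem 2.* For (a), put $\omega=\omega(G)$ and $a=(\Delta\log\Delta)^{2/3}\le\Delta$. Take
$$k=\Bigl\lceil\frac{\Delta+\omega+a}2\Bigr\rceil,\qquad s_v=s=\omega+a,\qquad\varepsilon=\frac a{\omega+a}.$$
The hypotheses hold, $\varepsilon s=a$, and $1/\varepsilon\le3\Delta/a$. The error term is $O((\Delta/a)^2\log^2\Delta)=O(a)$.

For (b), we may assume $\gamma\le\Delta+1$, so that $2\gamma-d(v)\le3\Delta$. Put $a=\Delta^{3/4}(\log\Delta)^{1/2}\le\Delta$, and take
$$k=\Bigl\lceil\gamma+\frac a2\Bigr\rceil,\qquad s_v=2\gamma-d(v)+a,\qquad s=a,\qquad\varepsilon=\frac a{3\Delta+a}.$$
Then $1/s_v\le(1-\varepsilon)/(2\gamma-d(v))$, so (6) holds. The error term is $O((\Delta/a)^3\log^2\Delta)=O(a)$. ∎

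The rest of this section proves Proposition 5. Set
$$R=\Bigl\lceil\frac2\varepsilon\log(\Delta+1)\Bigr\rceil,\qquad q=k+R+1,\qquad D=(\Delta+1)^{R+4},\qquad p=\lceil\log(4D)\rceil .$$
Then $2\le R\le p=O(\ell)$. We may assume $q\le\Delta$, since otherwise greedy colouring gives $\chi(G)\le q$. Hence
$$q^{1/p}\le\exp(\varepsilon/2).\tag{7}$$
We write $\|Y\|=(\mathbb E|Y|^p)^{1/p}$.

We shall find a partial $q$-colouring of $G$ in which every vertex has few uncoloured neighbours. The uncoloured vertices can then be coloured greedily with new colours.

### 3.1 Holes and moves

An *instance* $(H,L)$ consists of an induced subgraph $H$ of $G$ and lists $L(v)\subseteq\{1,\dots,q\}$ for $v\in V(H)$. A *partial colouring* assigns colours from their lists to some of the vertices, with adjacent coloured vertices receiving different colours.

Let $\Omega(H,L)$ be the set of partial colourings that colour the maximum possible number of vertices. All probabilities for an instance refer to a uniformly random $\sigma\in\Omega(H,L)$. The uncoloured vertices of $\sigma$ are its *holes*.

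A *move* of $\sigma$ is an ordered pair $(h,u)$ such that:

- $h$ is a hole;
- $u$ is a coloured neighbour of $h$ with $\sigma(u)\in L(h)$;
- no other neighbour of $h$ has colour $\sigma(u)$.

The move *starts* at $h$ and *ends* at $u$. To perform it, give $h$ the colour of $u$ and uncolour $u$. The result $\sigma'$ lies in $\Omega(H,L)$. Moreover, $(u,h)$ is a move of $\sigma'$, and performing it returns $\sigma$.

By maximality, every colour in the list of a hole $h$ appears on a neighbour of $h$. If exactly $j$ of these colours appear only once, then $j+2(|L(h)|-j)\le d_G(h)$. Therefore
$$\text{if $h$ is a hole and $|L(h)|\ge k$, then at least $s_h$ moves start at $h$.}\tag{8}$$

For $S\subseteq V(H)$, let $X_S(\sigma)$ be the number of holes in $S$, and let
$$W_S(\sigma)=\sum_{\substack{(h,u)\text{ a move of }\sigma\\ u\in S}}\frac1{s_u}.$$

We need two forms of conditioning.

**Lemma 6.** *Let $\sigma$ be uniform on $\Omega(H,L)$. In each part, assume that the conditioning event has positive probability.*

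1. *Condition on the class of a colour $c$ being exactly $I$. Then the restriction of $\sigma$ to $H-I$ is uniform on $\Omega(H-I,L-c)$, where $L-c$ is obtained by deleting $c$ from every list.*
2. *Condition on the restriction of $\sigma$ to $V(H)\setminus\Lambda$. Then the restriction of $\sigma$ to $\Lambda$ is uniform on $\Omega(H[\Lambda],L')$, where $L'(v)$ is $L(v)$ minus the colours on neighbours of $v$ outside $\Lambda$.*

*Proof.* In both cases, restriction is a bijection from the partial colourings satisfying the condition to the partial colourings of the smaller instance. It changes the number of coloured vertices by a constant. Some member of $\Omega(H,L)$ satisfies the condition, so the members that do correspond exactly to the maximum partial colourings of the smaller instance. ∎

Reversibility bounds the number of holes in a set in terms of the moves ending there.

**Lemma 7.** *If $|L(v)|\ge k$ for all $v\in S$, then*
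$$\|X_S\|\le p+\bigl\|W_S\,\mathbf 1_{\{X_S\ge2\}}\bigr\|.$$

*Proof.* Write $X=X_S$ and $W=W_S$. Let $g(x)=\max(x-1,0)^{p-1}$, which is nonnegative and nondecreasing. By (8),
$$\sum_\sigma X(\sigma)\,g(X(\sigma)-1)\le\sum_\sigma\ \sum_{\substack{(h,u)\text{ a move of }\sigma\\ h\in S}}\frac{g(X(\sigma)-1)}{s_h}.$$
Performing $(h,u)$ gives a colouring $\sigma'$ with $X(\sigma')\ge X(\sigma)-1$. The reverse move $(u,h)$ of $\sigma'$ ends in $S$ and contributes $1/s_h$ to $W(\sigma')$. The map $(\sigma,h,u)\mapsto(\sigma',u,h)$ is injective. Hence
$$\mathbb E\,[X\,g(X-1)]\le\mathbb E\,[W g(X)].$$

Put $Z=\max(X-1,0)$, so that $g(X)=Z^{p-1}$. If $X\ge2$, Bernoulli's inequality gives
$$X\,g(X-1)\ge Z(Z-1)^{p-1}\ge Z^p-(p-1)Z^{p-1}.$$
If $X\le1$, the first and last expressions both vanish. By Hölder's inequality,
$$\|Z\|^p\le\mathbb E\bigl[(W\mathbf 1_{\{X\ge2\}}+p-1)Z^{p-1}\bigr]\le\bigl(\|W\mathbf 1_{\{X\ge2\}}\|+p-1\bigr)\|Z\|^{p-1}.$$
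Since $X\le Z+1$, the lemma follows. ∎

### 3.2 Cliquish sets

Call $S\subseteq V(H)$ *cliquish* for $(H,L)$ if, for **every** $\sigma\in\Omega(H,L)$, the holes of $\sigma$ in $S$ are pairwise adjacent. The set $S$ itself need not be a clique. Every singleton is cliquish.

For a colour $c$, let $Y_{S,c}(\sigma)$ be the number of moves that end at a vertex of $S$ with colour $c$. Put $Y_S=\max_cY_{S,c}$.

**Lemma 8.** *Let $S$ be cliquish for $(H,L)$.*

1. *If $\sigma\in\Omega(H,L)$ and $X_S(\sigma)\ge2$, then $W_S(\sigma)\le2\Delta/s+(1-\varepsilon)Y_S(\sigma)$.*
2. *Let $I$ be the class of colour $c$ in some member of $\Omega(H,L)$. Let $S'$ consist of the vertices $w\in V(H)\setminus I$ such that $c\in L(w)$, $w$ has exactly one neighbour in $I$, and this neighbour lies in $S$. Then $S'$ is cliquish for $(H-I,L-c)$. Whenever the class of $c$ is $I$, we have $Y_{S,c}=X_{S'}$.*

*Proof.* (1) Call a vertex of $S$ a *target* if some move ends there, and *rich* if at least two moves end there.

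Fix distinct holes $h_1,h_2\in S$. After a move ending at a target $u$, the vertex $u$ is a hole, and at least one of $h_1,h_2$ is still a hole. As $S$ is cliquish, $u$ is adjacent to $h_1$ or $h_2$. So there are at most $2\Delta$ targets. The targets that are not rich therefore contribute at most $2\Delta/s$ to $W_S$.

Let $u$ and $u'$ be rich targets of different colours. We can choose moves $(h,u)$ and $(h',u')$ with $h\ne h'$. They alter different colour classes, so they can be performed simultaneously. The result is a member of $\Omega(H,L)$ in which $u$ and $u'$ are holes. Thus $u$ and $u'$ are adjacent.

For each colour $c$ that appears on a rich target, choose a rich target $u_c$ of that colour with $s_{u_c}$ smallest. The chosen vertices form a clique. By (6), the rich targets contribute at most
$$\sum_c\frac{Y_{S,c}}{s_{u_c}}\le(1-\varepsilon)Y_S .$$

(2) Suppose that some $\tau\in\Omega(H-I,L-c)$ has distinct nonadjacent holes $h,h'\in S'$. Extend $\tau$ by giving $I$ the colour $c$. By Lemma 6(1), the extension lies in $\Omega(H,L)$.

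Let $u,u'\in S$ be the unique neighbours of $h,h'$ in $I$. Uncolour $u$ and $u'$, and give $h$ and $h'$ the colour $c$. The result is a partial colouring.

- If $u=u'$, it colours more vertices than the maximum, which is impossible.
- If $u\ne u'$, it lies in $\Omega(H,L)$ and has holes $u,u'\in S$. These are nonadjacent because both lie in $I$. This contradicts that $S$ is cliquish.

So $S'$ is cliquish. Finally, when the class of $c$ is $I$, the moves counted by $Y_{S,c}$ correspond bijectively to the holes in $S'$. ∎

For an integer $t\ge0$, call $S$ *$t$-safe* if every vertex at distance at most $t$ from $S$ in $H$ has a list of size at least $k+t$. Define
$$m_0=\Delta+1,\qquad m_t=p+\frac{2\Delta}s+\exp(-\varepsilon/2)\,m_{t-1}\quad(t\ge1).$$

**Lemma 9.** *In every instance, every cliquish $t$-safe set $S$ satisfies $\|X_S\|\le m_t$. If $t\ge1$, it also satisfies $\|Y_S\|\le\exp(\varepsilon/2)\,m_{t-1}$.*

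*Proof.* We use induction on $t$, simultaneously for all instances. For $t=0$, the holes in $S$ form a clique, so $X_S\le\Delta+1$.

Let $t\ge1$. Fix a colour $c$ and condition on its class $I$. The set $S'$ of Lemma 8(2) is cliquish for $(H-I,L-c)$. It is also $(t-1)$-safe there. Indeed, each of its vertices has a neighbour in $S$, deleting $I$ does not decrease distances, and each list loses at most one colour.

By Lemma 6(1) and the induction hypothesis, $\mathbb E[Y_{S,c}^p\mid I]\le m_{t-1}^p$. Averaging over $I$ and summing over $c$ gives $\mathbb E\,Y_S^p\le q\,m_{t-1}^p$. By (7), this is the claimed bound on $\|Y_S\|$.

Lemmas 7 and 8(1) now give
$$\|X_S\|\le p+\frac{2\Delta}s+(1-\varepsilon)\exp(\varepsilon/2)\,m_{t-1}\le m_t .\qquad∎$$

By the choice of $R$ and the inequality $1-\exp(-\varepsilon/2)\ge\varepsilon/4$,
$$m_R\le1+\frac4\varepsilon\Bigl(p+\frac{2\Delta}s\Bigr).\tag{9}$$
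Put $B=p+2\Delta m_R/s$.

**Lemma 10.** *In every instance, every $(R+1)$-safe set $S$ with $|S|\le\Delta$ satisfies*
$$\mathbb P(X_S\ge3B)\le\frac1{4D}.$$

*Proof.* For $u\in S$, the singleton $\{u\}$ is cliquish and $(R+1)$-safe. The number of moves ending at $u$ equals $Y_{\{u\}}$, and Lemma 9 gives $\|Y_{\{u\}}\|\le2m_R$. By the triangle inequality, $\|W_S\|\le2\Delta m_R/s$. Lemma 7 then gives $\|X_S\|\le B$. By Markov's inequality,
$$\mathbb P(X_S\ge3B)\le3^{-p}\le\frac1{4D}.\qquad∎$$

### 3.3 Completing the colouring

We use the lopsided local lemma in the following standard form; see [8] and [2, Section 5.1].

> Let $(\mathcal A_i)$ be a finite family of events, and let $D\ge1$. Suppose that each index $i$ has a set $\Gamma(i)$ of at most $D$ indices such that
> $$\mathbb P\Bigl(\mathcal A_i\Bigm|\bigcap_{j\in J}\overline{\mathcal A_j}\Bigr)\le\frac1{4D}$$
> whenever $J\cap\Gamma(i)=\emptyset$ and the conditioning event has positive probability. Then with positive probability no $\mathcal A_i$ occurs.

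*Proof of Proposition 5.* Give every vertex of $G$ the list $\{1,\dots,q\}$, and let $\sigma$ be a uniformly random maximum partial colouring. Let $\mathcal A_v$ be the event that $N(v)$ contains at least $3B$ holes. Let $\Gamma(v)$ be the set of vertices at distance at most $R+4$ from $v$. Then $|\Gamma(v)|\le D$.

Fix $v$, and let $\Lambda$ be the set of vertices at distance at most $R+3$ from $v$. Condition on any possible restriction of $\sigma$ to $V(G)\setminus\Lambda$. By Lemma 6(2), the colouring inside $\Lambda$ is uniform on $\Omega(G[\Lambda],L')$.

A vertex at distance at most $R+2$ from $v$ has no neighbour outside $\Lambda$, so it keeps all $q=k+R+1$ colours. Thus $N(v)$ is $(R+1)$-safe in this instance. By Lemma 10, the conditional probability of $\mathcal A_v$ is at most $1/(4D)$.

If $w\notin\Gamma(v)$, then $N(w)\cap\Lambda=\emptyset$, so $\mathcal A_w$ is determined by the colouring outside $\Lambda$. The hypothesis of the local lemma follows by averaging over these outside colourings.

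Hence there is a partial $q$-colouring in which every vertex has fewer than $3B$ uncoloured neighbours. Colour its holes greedily with $\lceil3B\rceil$ new colours. By (9) and $R\le p=O(\ell)$,
$$\chi(G)\le k+R+1+\lceil3B\rceil=k+O\!\left(\ell+\frac\Delta{\varepsilon s}\Bigl(\ell+\frac\Delta s\Bigr)\right).$$
This proves Proposition 5, and with it Theorem 2. ∎

## 4. The second Erdős–Nešetřil problem

Theorem 2(b) can be applied to the graph on $E(G)$ in which conflicting edges are adjacent. It gives $\chi'_s(G)\le(\frac54+o(1))\Delta^2$ provided that every set $K$ of pairwise conflicting edges satisfies
$$\sum_{f\in K}\frac1{\frac52\Delta^2-c(f)}\le1 ,$$
where $c(f)$ is as in Section 2. Equality holds for the balanced blow-up of $C_5$. I do not know whether the inequality holds in general. If it does, the second problem is settled asymptotically.
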